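\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Generators of higher contact Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

The problem of generating groups of birational maps has seen much progress
in recent years, see e.g.~\cite{BLZ21} or \cite{BSY22}. For maps which
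preserve a contact structure, the problem goes back to Klein \cite{Kle26}.
He conjectured that every birational contact transformation of the plane is
a product of point transformations and Legendre transformations. Gizatullin
\cite{Giz08} proved this for polynomial automorphisms. The birational group
was studied by Cerveau and D\'eserti \cite{CD18}, who record the conjecture
as open.

In this note we consider the question in any number of variables. Let $G_n$
be the group of birational contact transformations of $\C^n$. There are two
natural ways to give Klein's statement a better chance. One can admit all
transformations in fewer variables as generators, hoping for an induction on
$n$. One can also allow auxiliary variables, and ask for a factorization in
some $G_{n+k}$. We show that both versions fail.

The first result is theorem~\ref{thm:main}. \emph{For every $n\geq 2$, the
group $G_n$ is not generated by the point transformations, the
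transformations with constant multiplier, the transformations which fix a
coordinate, and those of degree at most a given bound, all taken together.}
Since a transformation in fewer variables fixes a coordinate, examples in one
dimension say nothing about the next. Our examples are explicit. We write
$\C^n$ as the quotient of a torus $T$ by the symmetric group $\Gamma$, and
consider the maps
$$
\begin{array}{rccc}
  h_b : & T^*T & \dashrightarrow & T^*T\\
  & (t,\mu) & \mapsto &
  \bigl(t\cdot\prod_{\beta\in\Gamma b}\beta(\mu_\beta),\ \mu\bigr)
\end{array}
$$
where $b$ is a long cocharacter and $\mu_\beta$ is the momentum in the
direction $\beta$. The product is the Horn--Kapranov parametrization of
\cite{Kap91}. A multiplicity estimate in the tradition of Noether and Fano
yields an integer which is changed by $h_b$, but by none of the generators.

The second result is theorem~\ref{thm:stable}. \emph{There is an element of
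$G_4$ which is not a product of point transformations and polynomial contact
automorphisms, however many variables are added.} The Legendre transformation
is such an automorphism. The example is Mukai's elementary transformation
\cite{Muk84}, performed along a family of Severi--Brauer surfaces. These
families were applied to ordinary Cremona groups in \cite{BSY22}. The idea of
separating a map from a set of generators by the birational geometry of its
exceptional locus is that of Hudson and Pan \cite{Pan99}.

\section{Setup}

We work over $\C$ and assume throughout that $n\geq 2$. A \emph{contact
transformation} of $\C^n$ is a birational self-map $\varphi$ of the space
$\C^{2n-1}$, with coordinates $x_1,\dots,x_n,p_1,\dots,p_{n-1}$, such that
$$
\varphi^*\alpha=\lambda\alpha,\qquad\text{where}\quad
\alpha=dx_n-\sum_{i<n}p_i\,dx_i .
$$
The rational function $\lambda$ is the \emph{multiplier}. The Legendre
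transformation exchanges $x_i$ with $p_i$ for $i<n$, and replaces $x_n$ by
$\sum p_ix_i-x_n$. Its multiplier is $-1$.

It is convenient to pass to the cotangent bundle. Introduce a variable
$\xi_n$, set $\xi_i=-p_i\xi_n$ for $i<n$, and extend $\varphi$ by
$\varphi^*\xi_n=\xi_n/\lambda$. This identifies $G_n$ with the group of
birational self-maps of $T^*\C^n$ which preserve the Liouville form
$\theta=\sum\xi_i\,dx_i$. Such maps preserve $\omega=d\theta$, the Poisson
bracket, and the Euler field of the fibers. The words ``homogeneous'' and
``degree'', applied to functions, refer to this Euler field. The \emph{point
transformations} are the cotangent lifts of birational self-maps of $\C^n$.

Let $\delta(\varphi)$ be the common degree of the numerator and denominator
of $\varphi^*x_1$, written in lowest terms over the ring
$R_0:=\C(x)[\xi]$. For $\delta\geq0$, we consider the subgroup
$$
H_{n,\delta}:=\bigl\langle\,\varphi\in G_n \;\big|\;
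\delta(\varphi)\leq\delta\ \text{ or $\varphi$ has constant multiplier}\,
\bigr\rangle .
$$
It contains the point transformations, the Legendre transformation, all
transformations which fix one of the $x_i$, and all those which have degree
at most $\delta$ as self-maps of $\P^{2n-1}$.

Next, let $T=\{t_0t_1\cdots t_n=1\}\subset(\C^*)^{n+1}$, with the action of
$\Gamma=S_{n+1}$. Its lattices of cocharacters and characters are
$$
N=\Bigl\{\beta\in\Z^{n+1}\;\Big|\;\sum\beta_i=0\Bigr\},\qquad
M=\Z^{n+1}/\Z(1,\dots,1).
$$
We identify $T/\Gamma$ with $\C^n$ by the elementary symmetric functions.
Then $K:=\C(T^*T)$ is a Galois extension of $F:=\C(x,\xi)$ with group
$\Gamma$. Every $\beta\in N_\C$ is an invariant vector field on $T$, and so
defines a function $\mu_\beta\in K$ of degree one. With
$\mu_i:=\mu_{e_i-e_0}$, we have $K=\C(t_1,\dots,t_n,\mu_1,\dots,\mu_n)$ and
\begin{equation}\label{eq:theta}
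  \theta=\sum_{i=1}^n\mu_i\dlog t_i .
\end{equation}
The sign of the bracket is chosen so that $D_i:=\{\mu_i,\,\cdot\,\}$ equals
$t_i\,\partial/\partial t_i$. Thus $D_it^m=(m_i-m_0)t^m$ for $m\in M$.

A \emph{polarization} is a subring $R=\varphi^*R_0\subset F$ with
$\varphi\in G_n$. Let $\V(R)$ be the set of those $\Q$-valued valuations $v$
of $K$ which restrict on $F$ to $\ord_s$, for some homogeneous prime element
$s\in R$. The \emph{weight} $m_v$ is $\deg s$, divided by the number of
extensions of $\ord_s$ to $K$. The group $\Gamma$ permutes these extensions
transitively. Factoring the norm of $h$ into primes of $R$, we therefore
obtain
\begin{equation}\label{eq:product}
  \sum_{v\in\V(R)}m_v\,v(h)=\deg h
\end{equation}
for every homogeneous $h\in K^*$. If $h$ has degree zero, its \emph{height}
is
$$
\hgt_R(h):=\sum_v m_v\max\{0,v(h)\}=\frac12\sum_v m_v\,|v(h)| .
$$
In particular, $\delta(\varphi)=\hgt_{R_0}(\varphi^*x_1)$.

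\section{The valuations of a polarization}

Fix a polarization $R$. We will see that the Liouville form leaves few
possibilities for the behaviour of the functions $\mu_\beta$ along a
valuation $v\in\V(R)$. We begin with a local description of $v$.

After a change of coordinates by an element of $G_n$, we can write
$R=\C(x)[\xi]$ and $\theta=\sum\xi_i\,dx_i$, and assume that
$s\in\C[x,\xi]$ is an irreducible polynomial. Choose $y_2,\dots,y_{2n}$ among
the coordinates so that $(s,y)$ is \'etale at the generic point of
$\{s=0\}$. Then $K$ embeds into the field of Puiseux series in $s$ over
$\overline{\C(y)}$, in such a way that $v$ is the order of a series and $F$
consists of Laurent series. The partial derivatives with respect to $s$ and
$y_j$ act term by term. The substitution $s^a\mapsto e^{2\pi i a}s^a$ fixes
$F$, and so induces an element $\gamma_v\in\Gamma$.

For a differential form $\eta$, let $v(\eta)$ be the least valuation of its
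coefficients with respect to $ds/s,dy_2,\dots,dy_{2n}$. If $\eta$ is a
$1$-form with $v(\eta)\geq0$, let $\res\eta$ be the constant term of the
coefficient of $ds/s$.

\begin{lem}\label{lem:local}
  Let $g,h\in K^*$. Then the following holds.
  \begin{enumerate}
  \item We have $v(\dlog h)\geq0$ and $\res\dlog h=v(h)$. If $v(h)=0$ and the
    leading coefficient of $h$ lies in $\C$, then $v(\dlog h)>0$.
  \item We have $v(\theta)=0$, $\res\theta=0$ and $v(\omega^n)=1$.
  \item We have $v(\{g,h\})\geq v(g)+v(h)-1$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Statement (1) follows by differentiating the series. The form $\theta$ is
  regular along $\{s=0\}$, so its residue vanishes. Its restriction to this
  hypersurface is non-zero, because a subvariety of dimension $2n-1>n$ is not
  isotropic. Moreover, $\omega^n$ is a unit times
  $ds\wedge dy_2\wedge\dots\wedge dy_{2n}$. This gives (2). For (3), expand
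  the bracket in the coordinates $(s,y)$. Its coefficients are regular, and
  $\partial/\partial s$ occurs at most once in each term.
\end{proof}

The valuation $v$ induces a $\gamma_v$-stable filtration on the space
$\{\mu_\beta\mid\beta\in N_\C\}$. We can therefore choose a basis
$\ell_1,\dots,\ell_n$ of eigenvectors of $\gamma_v$, with valuations
$a_1\leq\dots\leq a_n$, such that
$$
v\Bigl(\sum c_j\ell_j\Bigr)=\min\{a_j\mid c_j\neq0\}\qquad(c_j\in\C).
$$
A look at leading terms shows that $\ell_j$ has eigenvalue $e^{2\pi i a_j}$.
We write $w(v):=-a_1$ for the largest pole order of the $\mu_\beta$, and
define $\nu\in N_\Q$ by $v(t^m)=\langle m,\nu\rangle$.

\begin{prop}\label{prop:types}
  Every $v\in\V(R)$ is of exactly one of the following types.
  \begin{description}
  \item[Polar] $w(v)\geq\frac1{n+1}$ and $\sum a_j\leq\frac12$.
  \item[Ordinary] All $a_j$ vanish. The valuation $v$ is non-negative on
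    $\C[T^*T]$, and its center is a divisor in $T^*T$.
  \item[Reflective] $(a_j)=(0,\dots,0,\frac12)$, and $\ell_n$ is
    proportional to some $\mu_{e_i-e_j}$.
  \item[Toric] $(a_j)=(0,\dots,0,1)$. In this case $\nu\in N$ and
    $\mu_\nu\in\C\ell_n$. The restriction of $v$ to $\C(\mu)$ is
    $\ord_{\ell_n}$, and $v(D_ih)\geq v(h)$ for all $i$ and all $h\in K$.
  \end{description}
\end{prop}

\begin{proof}
  Equation~\eqref{eq:theta} gives $0=v(\theta)\geq-w(v)$, so that
  $w(v)\geq0$. Up to a non-zero constant,
  $$
  \omega^n=\ell_1\cdots\ell_n\cdot
  \dlog\ell_1\wedge\dots\wedge\dlog\ell_n\wedge
  \dlog t_1\wedge\dots\wedge\dlog t_n .
  $$
  By lemma~\ref{lem:local}, we obtain $\sum a_j\leq1$. Since $\gamma_v$ has
  determinant $\pm1$ on $N_\C$, the sum $\sum a_j$ lies in $\frac12\Z$. We
  also note that if $w(v)=0$, then $\res\theta$ is the constant term of
  $\mu_\nu$. Hence
  \begin{equation}\label{eq:nu}
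    w(v)=0\quad\Longrightarrow\quad \nu=0\ \text{ or }\ v(\mu_\nu)>0 .
  \end{equation}

  \subsubsection*{The case where $\sum a_j=1$}
  Here the forms $\dlog\ell_j$ and $\dlog t_i$ are a basis, over the
  valuation ring, of the module of $1$-forms with $v\geq0$. It follows from
  \eqref{eq:theta} that $w(v)=-v(\theta)=0$. For $m\in M$, the function
  $t^{\gamma_vm-m}=\gamma_v(t^m)/t^m$ has valuation zero, and its leading
  coefficient is a root of unity. Its logarithmic differential has thus
  positive valuation. As this differential is an integer combination of the
  $\dlog t_i$, we conclude that $\gamma_vm=m$. Therefore $\gamma_v=1$, the
  valuation $v$ takes integer values, and $(a_j)=(0,\dots,0,1)$.

  The statement on $\nu$ now follows from \eqref{eq:nu}. The coefficient of
  $\dlog t_i$ in $\dlog h$ is $D_ih/h$, which gives $v(D_ih)\geq v(h)$.
  Finally, let $h$ be a polynomial in $\ell_1,\dots,\ell_{n-1}$ with
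  $v(h)>0$. Then $v(dh)>0$, so all partial derivatives of $h$ have positive
  valuation. By induction on the degree, $h=0$. This shows that
  $v=\ord_{\ell_n}$ on $\C(\mu)$, and $v$ is toric.

  \subsubsection*{The case where $\sum a_j\leq\frac12$}
  The eigenvalues of a permutation of $n+1$ letters are roots of unity of
  order at most $n+1$. If $w(v)>0$, it follows that $w(v)\geq1/(n+1)$, and
  $v$ is polar.

  If $w(v)=0$, all $a_j$ lie in $[0,\frac12]$. The set of eigenvalues is
  stable under complex conjugation, so each $a_j$ is $0$ or $\frac12$. If
  $a_n=\frac12$, then $\gamma_v$ is a reflection, hence a transposition, and
  $v$ is reflective. Otherwise $\gamma_v=1$, and $\nu=0$ by \eqref{eq:nu}. The
  functions $\mu_i$ and $t_i^{\pm1}$ are then power series in $s$. Since
  $v(\omega^n)=1$, the Jacobian of $(\mu,t)$ with respect to $(s,y)$ is a
  unit. The constant terms of these series therefore generate a field of
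  transcendence degree $2n-1$, and $v$ is ordinary.
\end{proof}

Only finitely many valuations are polar or reflective. We measure the
complexity of $R$ by the number
$$
d(R):=1+\sum_{v\in\V(R)}m_v\,w(v),
$$
and set $c:=n^2+2n+2$.

\begin{lem}\label{lem:loss}
  The sum of $m_v(w(v)+1)$ over all polar and reflective valuations is at
  most $c\,d(R)$.
\end{lem}

\begin{proof}
  A polar valuation has $w(v)+1\leq(n+2)w(v)$, so the polar ones contribute
  at most $(n+2)d(R)$. For the others, apply \eqref{eq:product} to
  $\prod_{i<j}\mu_{e_i-e_j}$, which has degree $r=n(n+1)/2$. We find
  $$
  r\ \geq\ \frac12\sum_{v\text{ reflective}}m_v-r\,(d(R)-1).
  $$
  The reflective valuations thus contribute at most $n(n+1)d(R)$.
\end{proof}

In the opposite direction, we will now show that toric valuations are
plentiful. Call a vector $b\in N$ \emph{admissible} if it is primitive, if its
coordinates are pairwise distinct, and if $-b\notin\Gamma b$. We write
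$|b|:=\max_{i,j}(b_i-b_j)$.

\begin{lem}\label{lem:orbit}
  Let $b$ be admissible, and let $U\subset N_\C$ be a subspace of dimension
  $r<n$. The proportion of vectors of $\Gamma b$ which lie in $U$ is at most
  $r/2n$.
\end{lem}

\begin{proof}
  We may assume that $r>0$. If $n=2$, the line $U$ contains at most one of
  the six vectors, because these have equal length and $-b\notin\Gamma b$.

  Suppose that $r\leq n-2$. A vector of $U$ is determined by $r$ suitable
  coordinates. As $n+1-r\geq3$, the proportion is at most
  $$
  \frac1{(n+1-r)!}\ \leq\ \frac1{2(n+1-r)}\ \leq\ \frac r{2n}.
  $$

  Suppose finally that $r=n-1\geq2$. Then $U$ has an equation
  $\sum c_i\beta_i=0$, and we can choose three indices on which the $c_i$ are
  not all equal. Permuting these positions divides $\Gamma b$ into sets of
  six vectors. Each set lies on a real circle, in a plane on which
  $\sum c_i\beta_i$ is not constant. Three points of a circle are affinely
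  independent, so at most two of the six vectors lie in $U$. The proportion
  is at most $1/3\leq(n-1)/2n$.
\end{proof}

For an admissible $b$, let $\V_b(R)$ be the set of toric valuations for which
$\ell_n$ is proportional to $\mu_b$. This set is finite, since its members are
zeros of $\mu_b$.

\begin{cor}\label{cor:mass}
  The total weight of $\V_b(R)$ is at least $d(R)/8$.
\end{cor}

\begin{proof}
  Let $v$ be polar and write $w=w(v)$. For $\tau>0$, the vectors $\beta$ with
  $v(\mu_\beta)\geq\tau-w$ form a proper subspace of $N_\C$, of dimension
  $\#\{j\mid a_j+w\geq\tau\}$. Apply lemma~\ref{lem:orbit} to this subspace
  and integrate over $\tau$. The result is
  $$
  \frac1{|\Gamma|}\sum_{\beta\in\Gamma b}v(\mu_\beta)
  \ \leq\ -w+\frac1{2n}\sum_j(a_j+w)
  \ \leq\ -\frac w2+\frac1{4n}.
  $$
  Since $1\leq(n+1)w$, the right-hand side is at most
  $-\frac{n-1}{4n}w\leq-w/8$. The action of $\Gamma$ on $\V(R)$ preserves
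  $w$ and the weights. Consequently,
  $$
  \sum_{v\text{ polar}}m_v\,v(\mu_b)\ \leq\ -\frac{d(R)-1}8 .
  $$
  The vector $b$ is not proportional to any $e_i-e_j$. For a valuation which
  is not polar, $v(\mu_b)$ is therefore one if $v\in\V_b(R)$, and zero
  otherwise. By \eqref{eq:product}, the total weight of $\V_b(R)$ is at least
  $1+(d(R)-1)/8$.
\end{proof}

\section{Non-generation in every dimension}

We use these valuations to attach an integer to each polarization. Let $b$ be
admissible. By proposition~\ref{prop:types}, every $v\in\V_b(R)$ determines an
integer $k(v)$ such that
$$
v(t^m)=k(v)\,\langle m,b\rangle\qquad\text{for all }m\in M.
$$
Define $k_b(R)\in\Z$ as the weighted median of these numbers. In other words,
$k_b(R)$ is the least integer $k$ such that the valuations with $k(v)\leq k$
carry at least half of the weight of $\V_b(R)$.

The next proposition says that, if $b$ is long, any function of moderate
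height which involves $t$ determines $k_b(R)$. The symmetric group enters
through the Newton polytope of this function, which it prevents from being
thin in the direction of $b$.

\begin{prop}\label{prop:key}
  Let $f\in F$ be homogeneous of degree zero, with $f\notin\C(\mu)$. Then
  there is a number $\kappa\in\Q$, depending only on $f$ and $b$, such that
  every polarization $R$ satisfies
  $$
  |k_b(R)-\kappa|\ \leq\ \frac{64}{|b|}
  \left(\frac{\hgt_R(f)}{d(R)}+nc\right).
  $$
\end{prop}

\begin{proof}
  Write $f=P/Q$, where $P$ and $Q$ are coprime elements of the factorial ring
  $\C[T^*T]=\C[\mu][M]$, homogeneous of the same degree $e$. A \emph{term} is
  a non-zero summand $a(\mu)t^m$ in the expansion of $P$ or $Q$ with respect
  to $t$. Let $S\subset M$ be the set of exponents of all terms. It has at
  least two elements, because $f\notin\C(\mu)$.

  Since $f$ is invariant, an element of $\Gamma$ multiplies $P$ and $Q$ by one
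  and the same unit, and so takes $S$ to a translate. The set of differences
  $S-S$ is therefore $\Gamma$-stable. Put
  $$
  \rho:=\max\{u_i-u_j\mid u\in S-S,\ 0\leq i,j\leq n\}\ \geq\ 1 .
  $$
  Choose $i,j$ with $b_i-b_j=|b|$. By symmetry, there is a $u\in S-S$ with
  $u_i-u_j=\rho$. Exchanging $u_i$ and $u_j$ changes $\langle u,b\rangle$ by
  $\rho|b|$. One of these two elements of $S-S$, which we call $u$ again,
  satisfies
  \begin{equation}\label{eq:wide}
    |\langle u,b\rangle|\ \geq\ \rho\,|b|/2 .
  \end{equation}
  Pick terms $A,B$ whose exponents differ by $u$, write
  $g:=A/B=a(\mu)t^u$ with $a\in\C(\mu)$, and set
  $$
  \kappa:=-\ord_{\mu_b}(a)/\langle u,b\rangle .
  $$
  None of these choices involves $R$. We claim that
  \begin{equation}\label{eq:claim}
    \hgt_R(g)\ \leq\ \hgt_R(f)+n\rho c\,d(R).
  \end{equation}

  \subsubsection*{Proof of the claim}
  For each $i$, the eigenvalue $m_i-m_0$ of $D_i$ takes at most $\rho+1$
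  values as $m$ runs through $S$. Up to a non-zero constant, every term is
  thus obtained from $P$ or $Q$ by applying at most $n\rho$ operators of the
  form $D_i-j$, with $j\in\Z$. By lemma~\ref{lem:local}(3), such an operator
  lowers $v$ by at most $w(v)+1$. Hence
  $$
  \min\{v(A),v(B)\}\ \geq\ \min\{v(P),v(Q)\}-n\rho\,(w(v)+1).
  $$
  If $v$ is toric, the last summand can be omitted, because the $D_i$ do not
  lower $v$. It can also be omitted if $v$ is ordinary. In that case the
  left-hand side is non-negative, and the coprime elements $P$ and $Q$ do not
  both vanish on the center of $v$. By \eqref{eq:product},
  $$
  \hgt_R(f)=e-\sum_v m_v\min\{v(P),v(Q)\},
  $$
  and the same formula holds for $g$, $A$ and $B$. The claim now follows from
  lemma~\ref{lem:loss}.

  \subsubsection*{End of the proof}
  For $v\in\V_b(R)$, proposition~\ref{prop:types} gives
  $$
  v(g)=\langle u,b\rangle\,(k(v)-\kappa).
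  $$
  The valuations with $|k(v)-\kappa|\geq|k_b(R)-\kappa|$ carry at least half
  of the weight of $\V_b(R)$, because $k_b(R)$ is a median. By
  corollary~\ref{cor:mass}, their total weight is at least $d(R)/16$. Using
  \eqref{eq:wide} and \eqref{eq:claim}, we obtain
  $$
  \frac{d(R)}{16}\cdot\frac{\rho|b|}2\cdot|k_b(R)-\kappa|
  \ \leq\ 2\hgt_R(g)\ \leq\ 2\hgt_R(f)+2n\rho c\,d(R).
  $$
  As $\rho\geq1$, this implies the assertion.
\end{proof}

\begin{cor}\label{cor:invariant}
  Let $b$ be admissible, and assume that
  \begin{equation}\label{eq:long}
    |b|>64\,(\delta+4+2nc).
  \end{equation}
  Then $k_b(\varphi^*R_0)=k_b(R_0)$ for all $\varphi\in H_{n,\delta}$.
\end{cor}

\begin{proof}
  We first remark that no $h\in\C(\mu)$ satisfies $\{h,g\}=\pm1$ with
  $g\in K$. Indeed, $\{h,g\}=\sum(\partial h/\partial\mu_i)D_ig$. Expanded in
  the field $\C(\mu)((t_1))\cdots((t_n))$, this expression has no constant
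  term.

  Let $\psi$ be one of the generators of $H_{n,\delta}$, and let
  $\varphi\in G_n$ be arbitrary. It suffices to show that $k_b$ takes the same
  value on $R:=\varphi^*R_0$ and $R':=\varphi^*\psi^*R_0$.

  If $\delta(\psi)\leq\delta$, take $f:=\varphi^*\psi^*x_1$. Its bracket with
  $\varphi^*\psi^*\xi_1$ is $\pm1$, so $f\notin\C(\mu)$. We have
  $\hgt_R(f)\leq\delta$ and $\hgt_{R'}(f)=0$.

  If $\psi$ has constant multiplier, then $\eta:=\varphi^*\xi_n$ is an element
  of degree one of both $R$ and $R'$. Take
  $$
  f:=\eta^2/\sigma,\qquad\text{where}\quad
  \sigma:=\sum_{i<j}\mu_{e_i-e_j}^2\in F .
  $$
  The bracket of $\eta^2$ with $\varphi^*x_n/2\eta$ is $\pm1$, so again
  $f\notin\C(\mu)$. For $v\in\V(R)$, we have $v(\eta)\geq0$ and
  $v(\sigma)\geq-2w(v)$. Equation~\eqref{eq:product} then gives
  $\hgt_R(f)\leq2d(R)$. Likewise, $\hgt_{R'}(f)\leq2d(R')$.

  In either case, apply proposition~\ref{prop:key} to $R$ and $R'$, with the
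  same number $\kappa$. Since $d(R)\geq1$, we find
  $$
  |k_b(R)-k_b(R')|\ \leq\ \frac{64}{|b|}\,(\delta+4+2nc)\ <\ 1 .
  $$
  The two integers are therefore equal.
\end{proof}

It remains to move the median. For an admissible $b$, the map $h_b$ of the
introduction is defined by
$$
h_b^*\mu_i=\mu_i,\qquad
h_b^*t^m=t^m\prod_{\beta\in\Gamma b}\mu_\beta^{\langle m,\beta\rangle}.
$$
It is birational and commutes with $\Gamma$. The sum of the vectors in
$\Gamma b$ is zero, so that \eqref{eq:theta} gives
$$
h_b^*\theta-\theta=\sum_{\beta\in\Gamma b}\mu_\beta\dlog\mu_\beta
=\sum_{\beta\in\Gamma b}d\mu_\beta=0 .
$$
Thus $h_b$ descends to an element of $G_n$, which we denote by the same
symbol. These elements commute with one another.

\begin{thm}\label{thm:main}
  Let $n\geq2$ and $\delta\geq0$. If $b$ is admissible and satisfies
  \eqref{eq:long}, then no non-zero power of $h_b$ lies in $H_{n,\delta}$.
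  Moreover, $G_n$ contains a free abelian group of infinite rank which meets
  $H_{n,\delta}$ only in the identity.
\end{thm}

\begin{proof}
  The map $v\mapsto v':=v\circ(h_b^*)^{-1}$ is a bijection from $\V(R)$ to
  $\V(h_b^*R)$. It preserves the weights and the values on $\C(\mu)$, and so
  takes $\V_{b'}(R)$ to $\V_{b'}(h_b^*R)$ for every admissible $b'$. We have
  $$
  v'(t^m)=v(t^m)-\sum_{\beta\in\Gamma b}\langle m,\beta\rangle\,v(\mu_\beta).
  $$
  For $v\in\V_{b'}(R)$, the number $v(\mu_\beta)$ is one if $\beta=\pm b'$,
  and zero otherwise. It follows that
  $$
  k_b(h_b^*R)=k_b(R)-1,\qquad
  k_{b'}(h_b^*R)=k_{b'}(R)\quad\text{if }|b'|\neq|b| .
  $$
  The first statement is now a consequence of corollary~\ref{cor:invariant}.

  For the second, consider the vectors
  $$
  b(q):=\Bigl(1,2,\dots,n-1,\ q,\ -q-\tbinom n2\Bigr),\qquad q\geq n .
  $$
  They are admissible, the numbers $|b(q)|$ are distinct, and \eqref{eq:long}
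  holds for all $q$ beyond some $q_0$. A finite product
  $\prod_{q>q_0}h_{b(q)}^{j_q}$ changes $k_{b(q)}$ by $-j_q$. It can
  therefore lie in $H_{n,\delta}$ only if all $j_q$ vanish.
\end{proof}

For instance, take $n=3$ and $b=(1,2,4000,-4003)$. Then \eqref{eq:long} holds
with $\delta=0$. The contact transformation $h_b$ of three-space is not a
product of point transformations, Legendre transformations and
transformations which fix a coordinate.

\section{Adding variables}

We turn to the stable problem. An element $\varphi\in G_n$ acts on
$T^*\C^k\times T^*\C^n$ as $\id\times\varphi\in G_{n+k}$. For $k>0$ this map
lies in $H_{n+k,0}$, so the invariant of the previous section cannot detect
it. Let $E_m\subset G_m$ be the subgroup generated by the point
transformations and by those contact transformations which are polynomial
automorphisms of $\C^{2m-1}$. We will exhibit subvarieties along which no
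element of $E_m$ can be undefined.

Let $W$ be an irreducible coisotropic subvariety of a smooth symplectic
variety, so that $T_W^\perp\subset T_W$ at the smooth points. Denote by
$L_W\subset\C(W)$ the field of functions annihilated by $T_W^\perp$. We call
$W$ \emph{unruled} if there is no intermediate field
$L_W\subset L\subset\C(W)$ over which $\C(W)$ is a rational function field in
one variable. This property is preserved by any symplectic birational map
which is an isomorphism at the generic point of $W$.

\begin{lem}\label{lem:unruled}
  Let $W\subset T^*\C^m$ be coisotropic and unruled. Then $W$ dominates
  $\C^m$, and every element of $E_m$ is an isomorphism at the generic point of
  $W$.
\end{lem}

\begin{proof}
  Assume that $W$ does not dominate $\C^m$. Choose a polynomial $g(x)$ which
  vanishes on the image of $W$, and whose differential is non-zero at a
  general point of that image. Along $W$, the Hamiltonian field of $g$ lies in
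  $T_W^\perp\subset T_W$. Up to sign, its flow is the algebraic action
  $(x,\xi)\mapsto(x,\xi+\tau\,dg(x))$ of the additive group. We obtain a
  non-trivial action on $W$ which fixes $L_W$. But for any non-trivial action
  of the additive group, $\C(W)$ is a rational function field in one variable
  over the field of invariants. This is a contradiction. The same argument
  with $g=\xi_m$, whose flow translates $x_m$, shows that
  $W\not\subset\{\xi_m=0\}$.

  A point transformation is an isomorphism over a dense open subset of
  $\C^m$. A polynomial contact automorphism has a multiplier without zeros or
  poles, and thus induces an automorphism of $\{\xi_m\neq0\}$. Each generator
  of $E_m$ is therefore an isomorphism at the generic point of $W$, and takes
  $W$ to another unruled coisotropic subvariety. We conclude by induction on
  the length of a product.
\end{proof}

\begin{thm}\label{thm:stable}
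  There is a transformation $\varphi\in G_4$ such that
  $\id\times\varphi\notin E_{4+k}$ for every $k\geq0$.
\end{thm}

\begin{proof}
  Let $\P$ be the plane of lines in $\C^3$, and let $\P^\vee$ be the dual
  plane. The group $\Lambda=(\Z/3)^2$ acts faithfully on both, through the
  cyclic permutation of coordinates and the matrix
  $\operatorname{diag}(1,\zeta,\zeta^2)$, where $\zeta=e^{2\pi i/3}$. It has
  no fixed point. It also acts freely on $B=(\C^*)^2$, multiplying the
  coordinates by cube roots of unity. Set
  $$
  Y:=(\P\times B)/\Lambda,\qquad Y^\vee:=(\P^\vee\times B)/\Lambda .
  $$
  The fourfold $Y$ is birational to a vector bundle of rank two over an open
  subset of $\P/\Lambda$. This surface is unirational, hence rational by
  Castelnuovo's theorem. Thus $Y$ is rational, and so is $Y^\vee$.

  The moment maps for $\mathrm{SL}_3$ identify the complements of the zero
  sections in $T^*\P$ and $T^*\P^\vee$ with one and the same orbit, that of
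  the matrices $X$ of rank one with $X^2=0$. The two projections send $X$ to
  its image and to its kernel. The two Liouville forms agree, because both
  take the value $\tr(aX)$ on the vector field induced by
  $a\in\mathfrak{sl}_3$. The resulting birational map is Mukai's elementary
  transformation. Its product with the identity of $T^*B$ descends to a map
  $$
  \Phi:T^*Y\dashrightarrow T^*Y^\vee
  $$
  which respects the Liouville forms. Choose birational maps from $Y$ and
  $Y^\vee$ to $\C^4$. Their cotangent lifts turn $\Phi$ into an element
  $\varphi\in G_4$.

  Fix $k\geq0$. Viewing $\P$ as the zero section of $T^*\P$, we obtain a
  coisotropic subvariety
  $$
  W:=T^*\C^k\times(\P\times T^*B)/\Lambda\ \subset\ T^*(\C^k\times Y),
  $$
  which dominates $\C^k\times Y$. We will show that
  \begin{enumerate}
  \item the map $\id\times\Phi$ is not defined at any point of $W$, and
  \item $W$ is unruled.
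  \end{enumerate}
  These two statements imply the theorem. Indeed, $W$ corresponds to an
  unruled coisotropic subvariety of $T^*\C^{4+k}$. If $\id\times\varphi$ were
  in $E_{4+k}$, lemma~\ref{lem:unruled} would show that it is an isomorphism
  at the generic point of this subvariety. The image would be unruled, hence
  dominate $\C^{4+k}$, and could be carried back to
  $T^*(\C^k\times Y^\vee)$. Then $\id\times\Phi$ would be defined at the
  generic point of $W$, contrary to (1).

  For (1), restrict the map $X\mapsto\ker X$ to a fiber of $T^*\P$. It is
  constant on punctured lines through the origin, and takes different values
  on different lines. It thus has infinitely many limits at each point of the
  zero section. This remains true after taking products and dividing by a
  finite group.

  For (2), note that $T_W^\perp$ is the relative tangent bundle of
  $$
  W\to (T^*\C^k\times T^*B)/\Lambda .
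  $$
  Hence $L_W$ is the function field of the base, and the generic fiber is a
  Severi--Brauer surface $\Sigma$ over $L_W$. A rational point of $\Sigma$
  would give a $\Lambda$-equivariant rational map
  $T^*\C^k\times T^*B\dashrightarrow\P$. Represent this map by a polynomial
  with values in $\C^3$, in coordinates on which $\Lambda$ acts diagonally.
  Its leading coefficient in the lexicographic order would then be a fixed
  point of $\Lambda$ in $\P$. So $\Sigma$ has no rational point. By
  Ch\^atelet's theorem its Brauer class is non-zero, and thus of order three,
  see \cite[chs.~4 and 5]{GS06}.

  If $W$ were not unruled, $\Sigma$ would be birational over $L_W$ to
  $C\times\P^1$ for a smooth projective curve $C$. Being geometrically
  unirational, $C$ is a conic, and has a point over an extension of degree at
  most two. By Nishimura's lemma, the existence of a rational point is a
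  birational invariant of smooth projective varieties. This extension would
  therefore split $\Sigma$. By corestriction, the Brauer class of $\Sigma$
  would be killed by two, which is absurd.
\end{proof}

\end{document}
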